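# Bilinear restriction for orthonormal systems and sharp smoothing for the quantum Liouville equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Wolff–Tao bilinear restriction theorem to orthonormal systems, at the endpoint Lebesgue exponent and with the optimal Schatten exponent. For spheres and general curved hypersurfaces, the endpoint appears to be new even for a single pair of functions. As applications to the free quantum Liouville equation, we prove a sharp global smoothing estimate, determine the threshold for local smoothing, and find the sharp regularity in Carleson's maximal inequality for Schatten exponents $4/3\le p\le2$.

## 1. Results

Throughout, $d\ge2$, $n=d+1$, $z=(x,t)\in\mathbb R^n$, and $\mathfrak S^p$ is the Schatten class. Put
$$r_0=\frac{d+3}{d+1},\qquad p_0=\frac{d+3}{d+2}.$$

### 1.1 Bilinear restriction

For $j=1,2$, let $a_j\in C_c^\infty(\mathbb R^d)$ be nonzero, and let $\phi_j$ be real and smooth near $\operatorname{supp}a_j$. Define
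$$E_jf(z)=\int e^{iz\cdot\Phi_j(\xi)}a_j(\xi)f(\xi)\,d\xi,\qquad \Phi_j(\xi)=(\xi,\phi_j(\xi)).$$
We assume the following for all $\xi_j\in\operatorname{supp}a_j$.

**(H)** The vector $e=\nabla\phi_1(\xi_1)-\nabla\phi_2(\xi_2)$ is nonzero, and both Hessians $D^2\phi_j(\xi_j)$ are nondegenerate as quadratic forms on $e^\perp$.

Thus the two surfaces are transversal, and their second fundamental forms are nondegenerate on the intersection of their tangent spaces. This holds for transversal pieces of spheres, elliptic surfaces and the light cone. Curvatures of different signs are allowed.

The estimate $\|E_1f\,E_2g\|_r\lesssim\|f\|_2\|g\|_2$ fails for $r<r_0$. For $r>r_0$ it was proved by Wolff [W] for the cone and by Tao [T2] for elliptic surfaces. S. Lee [SL], Vargas [V] and Bejenaru [Be] treated more general surfaces. The endpoint $r=r_0$ was obtained for the cone by Tao [T1], and for the paraboloid by J. Lee [JL] and Yang [Y]. I know of no endpoint result for the sphere or under (H).

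For orthonormal systems, the linear theory is due to Frank, Lewin, Lieb and Seiringer [FLLS] and Frank and Sabin [FS]. Its endpoint cases were recently settled by Gong, Hadama and Toyoshima [HT, GHT]. Our main result is the bilinear counterpart.

**Theorem 1.** Assume (H). For all orthonormal systems $(f_j)$ and $(g_j)$ in $L^2(\mathbb R^d)$,
$$\Big\|\sum_j\nu_j\,E_1f_j\,E_2g_j\Big\|_{L^{r_0}(\mathbb R^{d+1})}\lesssim\|\nu\|_{\ell^{p_0}}.$$
The exponent $p_0$ cannot be increased.

### 1.2 The quantum Liouville equation

The solution of $i\partial_t\gamma(t)=[-\Delta,\gamma(t)]$ with datum $\gamma$ is $\gamma(t)=e^{it\Delta}\gamma e^{-it\Delta}$. Its density is $\rho_\gamma(x,t)=\gamma(t)(x,x)$. We state estimates for finite rank operators with Schwartz kernels; they extend by density.

The orthonormal Strichartz inequality of [FLLS] is
$$\|\rho_\gamma\|_{L^{(d+2)/d}(\mathbb R^{d+1})}\lesssim\|\gamma\|_{\mathfrak S^{(d+2)/(d+1)}}.\tag{1}$$
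We show that it belongs to a scale of estimates that gain up to $2/(d+3)$ derivatives. Let $P_k$, $k\in2^{\mathbb Z}$, be the Littlewood–Paley operators in $x$.

**Theorem 2.** If $r_0\le r\le\frac{d+2}d$, then
$$\sup_k\,k^{\frac{d+2}r-d}\,\|P_k\rho_\gamma\|_{L^r(\mathbb R^{d+1})}\lesssim\|\gamma\|_{\mathfrak S^{2r/(r+1)}}.$$
The Schatten exponent cannot be increased. For $r<r_0$ the estimate fails even in rank one.

Next let $Q$ be a unit cube in $\mathbb R^{d+1}$. Write $\alpha=1-1/r$ and $\beta=1-1/p$, and set
$$\begin{aligned}
s_*&=\min\Big\{\tfrac12,\ 1-\tfrac{d+1}2\alpha,\ 2-(d+2)\alpha,\ 1-\alpha-(d-1)\beta,\ 2-3\alpha-2(d-1)\beta,\ 1-d\beta\Big\},\\
s_\circ&=\min\Big\{1-\tfrac{d+2}2\alpha,\ 1-\alpha-d\beta,\ 1-(d+1)\beta\Big\}.
\end{aligned}$$

**Theorem 3.** Let $1\le p,r<\infty$, and suppose $s_\circ>0$.

(a) The estimate $\|\langle D\rangle^s\rho_\gamma\|_{L^r(Q)}\lesssim\|\gamma\|_{\mathfrak S^p}$ holds for $s<s_*$ and fails for $s>s_*$.

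(b) The estimate $\|\rho_{\langle D\rangle^{s/2}\gamma\langle D\rangle^{s/2}}\|_{L^r(Q)}\lesssim\|\gamma\|_{\mathfrak S^p}$ holds for $s<s_\circ$ and fails for $s>s_\circ$.

If $s_\circ<0$, both estimates fail already for $s=0$.

Pinaud [P] proved (b) for $0<s<1-(d+1)\alpha-2d\beta$ and asked whether this is optimal. He deduced that $\rho_\gamma$ has $s<\frac12-d\beta$ local derivatives, with $L^1$ integrability in time, when $p<\frac{2d}{2d-1}$. By Theorem 3, the true threshold at $r=1$ is $\min(\frac12,1-d\beta)$, for all $p<\frac{d+1}d$. Source terms in $L^1_t\mathfrak S^p$, as in [P], are covered by Minkowski's inequality.

Finally, Bez, Lee and Nakamura [BLN] posed Carleson's convergence problem for $\rho_\gamma$.

**Theorem 4.** Let $\frac43\le p\le2$ and $s>\frac14+\frac{d-1}{2p'}$. Then
$$\Big\|\sup_{|t|\le1}|\rho_\gamma(\cdot,t)|\Big\|_{L^1(|x|\le1)}\lesssim\|\langle D\rangle^s\gamma\langle D\rangle^s\|_{\mathfrak S^p}.$$
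Hence $\rho_\gamma(x,t)\to\rho_\gamma(x,0)$ for almost every $x$ as $t\to0$, whenever the right side is finite. The inequality fails for $s<\frac14+\frac{d-1}{2p'}$.

For $d\ge2$, Bez, Kinoshita and Shiraki [BKS] treated $s\ge d/4$, which is the threshold at $p=2$. At $p=1$ the threshold is $\frac d{2(d+1)}$ [Bo, DGL, DZ]. Interpolating these results is not sharp: for $d=2$ and $p=\frac43$ it gives $s>\frac5{12}$, whereas the threshold is $\frac38$.

We do not determine the threshold for $1<p<\frac43$, nor all cases of equality in Theorems 3 and 4.

### 1.3 Method and tools

We study $A[w]=E_1^*wE_2$. The new ingredient is a lossless Hilbert–Schmidt bound for $A[w]^*A[w']$ when $w$ and $w'$ are separated in time. Its square is an integral over quadrilaterals of wave packets, which we control by the following theorem.

**Nonlinear Brascamp–Lieb inequality** ([BBBCF, Theorem 1.1], with the finiteness criterion of [BCCT]). Let $B_i:\mathbb R^N\to\mathbb R^{N_i}$ be $C^2$ submersions near $y_0$. Let $L_i=dB_i(y_0)$ and $\theta_i\in[0,1]$. Suppose that $N=\sum\theta_iN_i$ and that $\dim W\le\sum\theta_i\dim L_iW$ for every subspace $W$. Then, for some neighbourhood $U$ of $y_0$ and all $F_i\ge0$,
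$$\int_U\prod_iF_i(B_i(y))^{\theta_i}\,dy\lesssim\prod_i\Big(\int F_i\Big)^{\theta_i}.$$

We pass to Schatten bounds by splitting operators into bounded and Hilbert–Schmidt parts. This idea goes back to Cwikel [Cw] and is used for linear estimates in [HT]. The Whitney and atomic decompositions follow Keel and Tao [KT]. The final summation is a Schatten version of Cotlar's lemma; compare [Ca].

The applications also use (1) and the classical local smoothing estimate of Constantin–Saut, Sjölin and Vega:
$$\|\langle x\rangle^{-1}e^{it\Delta}1_{|D|\ge N}f\|_{L^2(\mathbb R^{d+1})}\lesssim N^{-1/2}\|f\|_2.\tag{2}$$

A *weight* is a function in $L^2\cap L^\infty(\mathbb R^n)$ that vanishes for large $|t|$. Schatten norms are lower semicontinuous under weak convergence, so we truncate weights freely. The exponent $M$ may be taken arbitrarily large.

## 2. The quadrilateral estimate

Put
$$\omega(x,t)=\langle t\rangle^{1-d}\big\langle x/\langle t\rangle\big\rangle^{-2d}.$$

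**Proposition 5.** Suppose (H) holds at $(\xi_1^0,\xi_2^0)$. There is $\delta>0$ such that the following holds whenever $\operatorname{supp}a_j\subset B(\xi_j^0,\delta)$. Let $w,w'$ be weights supported in a common time slab of length $3R$. If $R>1$, assume that their time supports are at distance at least $R$. Then
$$\|A[w]^*A[w']\|_{\mathfrak S^2}^2+\|A[w]A[w']^*\|_{\mathfrak S^2}^2\lesssim\min(R,1)^2\iint|w(z)|^2|w'(z')|^2\,\omega(z-z')\,dz\,dz'.$$

In this section $i\in\mathbb Z/4$. The objects $\phi_i,\Phi_i,a_i,\xi_i^0$ depend only on the parity of $i$.

### 2.1 Geometry

Let $y=(p_i,\xi_i)_{i=1}^4\in\mathbb R^{4n+4d}$, where $p_i=(x_i,t_i)$. Define
$$B_i(y)=\big(p_i,\ \Phi_{i-1}(\xi_{i-1})-\Phi_i(\xi_i)\big)\in\mathbb R^{2n},$$
$$G(y)=\big(x_i-x_{i+1}+(t_i-t_{i+1})\nabla\phi_i(\xi_i)\big)_{i=1}^4\in\mathbb R^{4d}.$$

**Lemma 6.** Suppose that $G(y_0)=0$, $t_1\ne t_2$, and $\xi_i=\xi_i^0$ for all $i$. Then $B_1,\dots,B_4,G$, with exponents $\frac12,\frac12,\frac12,\frac12,1$, satisfy the hypotheses of the nonlinear Brascamp–Lieb inequality at $y_0$.

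*Proof.* The scaling condition is immediate.

Put $v_i=(-\nabla\phi_i(\xi_i^0),1)$ and $s_i=t_i-t_{i+1}$. The equation $G=0$ says that $p_i-p_{i+1}=s_iv_i$. Since $v_1,v_2$ are independent, $s_3=-s_1\ne0$.

Let $\mathcal P=\operatorname{span}(v_1,v_2)$. Let $\pi(X,T)$ be the orthogonal projection of $X+T\nabla\phi_i(\xi_i^0)$ onto $e^\perp$. This map does not depend on $i$, and its kernel is $\mathcal P$.

Write a tangent vector as $u=(Z_i,\Xi_i)_i$. Then
$$L_iu:=dB_i\,u=(Z_i,D_i),\qquad D_i=d\Phi_{i-1}\Xi_{i-1}-d\Phi_i\Xi_i.$$
We have $D_i\cdot v_i=\pm e\cdot\Xi_{i-1}$ and $D_i\cdot v_{i-1}=\pm e\cdot\Xi_i$. Hence
$$D_i\in\mathcal P^\perp\iff\Xi_{i-1},\Xi_i\in e^\perp.\tag{3}$$
Define flags in the source and in the target by $\mathcal V_0=0$, $\mathcal Y_0=0$, and
$$\begin{aligned}
\mathcal V_1&=\{u\in\ker dG:\ \Xi_i=0,\ \pi Z_i=0\text{ for all }i\},&\mathcal Y_1&=\mathcal P\times\{0\},\\
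\mathcal V_2&=\{u\in\ker dG:\ \Xi_i\in e^\perp\text{ for all }i\},&\mathcal Y_2&=\mathbb R^n\times\mathcal P^\perp,\\
\mathcal V_3&=\ker dG,&\mathcal Y_3&=\mathbb R^{2n}.
\end{aligned}$$
Then $L_i\mathcal V_k\subset\mathcal Y_k$. We claim that for each $k$ the four indices split into two pairs $\{i,j\}$, each satisfying
$$u\in\mathcal V_k,\quad L_iu,\,L_ju\in\mathcal Y_{k-1}\quad\Longrightarrow\quad u\in\mathcal V_{k-1}.\tag{4}$$

- For $k=3$, take $\{1,3\}$ and $\{2,4\}$, and use (3).

- For $k=2$, take $\{1,2\}$ and $\{3,4\}$. On $\mathcal V_2$ we have $\pi Z_{i+1}-\pi Z_i=s_iH_i\Xi_i$, where $H_i$ is the compression of $D^2\phi_i$ to $e^\perp$. By (H), $H_i$ is invertible. If $L_1u,L_2u\in\mathcal Y_1$, then $\pi Z_1=\pi Z_2=0$ and $\Xi_4=\Xi_1=\Xi_2$. Since $s_1\ne0$, these three vectors vanish. Thus $\pi Z_3=\pi Z_4=0$, and $s_3\ne0$ gives $\Xi_3=0$. The other pair is symmetric.

- For $k=1$, take $\{1,3\}$ and $\{2,4\}$. On $\mathcal V_1$ we have $Z_i-Z_{i+1}\in\mathbb Rv_i$. If two opposite $Z_i$ vanish, the other two lie in $\mathbb Rv_1\cap\mathbb Rv_2=0$.

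Given a subspace $W$, put $W_k=W\cap\mathcal V_k$. Let $\ell_{ik}$ be the dimension of the image of $L_iW_k$ in $\mathcal Y_k/\mathcal Y_{k-1}$. Then $\sum_k\ell_{ik}\le\dim L_iW$. Averaging (4) over the two pairs gives $\dim(W_k/W_{k-1})\le\frac12\sum_i\ell_{ik}$. Therefore
$$\dim W=\dim dG(W)+\dim W_3\le\dim dG(W)+\tfrac12\sum_i\dim L_iW.$$
Taking $W=\mathbb R^{4n+4d}$ shows also that all five differentials are surjective. ∎

### 2.2 Proof of Proposition 5

By symmetry it suffices to bound the first term. The operator $E_iE_i^*$ is convolution with $K_i(z)=\int e^{iz\cdot\Phi_i}|a_i|^2\,d\xi$. This kernel is bounded, and
$$|K_i(x,t)|\lesssim\langle x\rangle^{-M}\quad\text{for }|x|\ge C_0|t|,\tag{5}$$
where $C_0$ is independent of $\delta$.

Suppose $R\le1$. The restriction of $E_2$ to the slab has $L^2$ operator norm $O(R^{1/2})$. The operator $\bar wE_1E_1^*w'$ has kernel $O(|w(z)||w'(z')|\langle x-x'\rangle^{-M})$. These two facts give the claim.

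Now suppose $R>1$. The quantity to be bounded is $\Lambda(\bar w,w',\bar w',w)$, where
$$\Lambda(w_1,\dots,w_4)=\int\prod_iw_i(z_i)K_i(z_i-z_{i+1})\,dz_1\cdots dz_4.$$
Split each function into pieces over spatial cubes of side $R$. It suffices to prove, for four pieces whose cubes have a union of diameter $DR$, that
$$|\Lambda|\lesssim D^{-5d}R^{1-d}\prod_i\|w_i\|_2.\tag{6}$$
Indeed, we then bound the product by $\|w_1\|_2^2\|w_2\|_2^2+\|w_3\|_2^2\|w_4\|_2^2$ and sum over the cubes.

If $D$ exceeds a large constant, (5) applies to one of the kernels, and (6) follows from $\|w_i\|_1\lesssim R^{n/2}\|w_i\|_2$. After a translation we may therefore assume that every $w_i$ is supported in $|z|\le CR$, with $C$ independent of $\delta$.

**Passage to phase space.** Put $h=R^{1/2}$. Fix a real $g\in C_c^\infty(B(0,\frac14))$ with $\|g\|_2=1$. The short-time Fourier transform gives
$$h^{n/2}w_i(hz)=\iint c_i(u,\zeta)e^{i\zeta\cdot z}g(z-u)\,du\,d\zeta,\qquad\|c_i\|_2\sim\|w_i\|_2.$$
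Here $c_i(u,\cdot)=0$ unless $u$ is within distance $\frac14$ of $h^{-1}\operatorname{supp}w_i$.

Fix $\chi\in C_c^\infty(B(0,\delta))$ with integral one. Then
$$K_i(hz)=\int e^{ihz\cdot\Phi_i(\xi)}b_i(z,\xi)\,d\xi,$$
where
$$b_i(z,\xi)=\int\chi(\eta)\,|a_i(\xi+\eta/h)|^2\,e^{ihz\cdot(\Phi_i(\xi+\eta/h)-\Phi_i(\xi))}\,d\eta.$$
The last phase equals $(x+t\nabla\phi_i(\xi))\cdot\eta$ plus $t/h$ times a function of $\eta$ with uniformly bounded derivatives. For $|t|\lesssim h$, integration by parts thus gives
$$|\partial_z^\nu b_i(z,\xi)|\lesssim\langle x+t\nabla\phi_i(\xi)\rangle^{-M}.$$

Insert these expansions into $\Lambda$ and write $u_i=hp_i$. The phase is linear in each $z_i$, with frequency $\zeta_i-h(\Phi_{i-1}(\xi_{i-1})-\Phi_i(\xi_i))$. The amplitude is supported in $|z_i-u_i|\le\frac14$, and all its derivatives are $O(\langle hG\rangle^{-M})$. Integrating by parts in the $z_i$ gives
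$$|\Lambda|\lesssim h^{6n}\int_{\Omega_\delta}\prod_iW_i(hB_i(y))\,\langle hG(y)\rangle^{-M}\,dy.\tag{7}$$
The factor $h^{6n}$ consists of $h^{2n}$ from rescaling $\Lambda$ and $h^{4n}$ from $du=h^{4n}dp$. The function $W_i$ is the convolution of $|c_i|$ with $\langle\zeta\rangle^{-M}$ in $\zeta$, so $\|W_i\|_2\lesssim\|w_i\|_2$. The domain is
$$\Omega_\delta=\{|p_i|\le C+1,\ \ |t_1-t_2|\ge\tfrac12,\ \ |\xi_i-\xi_i^0|\le2\delta\}.$$

**Choice of $\delta$.** As $\delta\downarrow0$, the compact sets $\Omega_\delta\cap\{|G|\le\delta\}$ decrease to a compact set of points to which Lemma 6 applies. For small $\delta$ they are therefore covered by finitely many Brascamp–Lieb neighbourhoods. Fix such a $\delta$.

Apply the inequality with $F_i=W_i(h\,\cdot)^2$ and $F_5=\langle h\,\cdot\rangle^{-M}$. The part $|G|\le\delta$ of (7) is then at most a constant times
$$h^{6n}\,h^{-4n}\,h^{-4d}\prod_i\|w_i\|_2=R^{1-d}\prod_i\|w_i\|_2.$$
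On the remaining part use $W_i(u,\zeta)\lesssim\|c_i(u,\cdot)\|_2$ and Cauchy–Schwarz in each $p_i$. This gives $O(h^{6n-M})\prod\|w_i\|_2$. Hence (6) holds. ∎

## 3. From Hilbert–Schmidt bounds to endpoint Schatten bounds

This section is abstract. Let $U_j(t):\mathcal H_j\to L^2(\mathbb R^d;\mathcal K)$ be uniformly bounded and strongly continuous, where $\mathcal H_j$ and $\mathcal K$ are Hilbert spaces. Put
$$A[w]=\int U_1(t)^*w(\cdot,t)U_2(t)\,dt,\qquad w_I=1_I(t)w,\qquad A_I=A[w_I],\qquad A'_I=A[w'_I].$$
Assume that there are $\sigma,\kappa>0$ such that, for all weights and all intervals with $|I|=|J|\le\operatorname{dist}(I,J)$,
$$\|A_I^*A_J'\|_{\mathfrak S^2}+\|A_I(A'_J)^*\|_{\mathfrak S^2}\le\kappa\operatorname{dist}(I,J)^{-\sigma}\|w_I\|_2\|w_J'\|_2.\tag{8}$$

**Proposition 7.** Let $q=\sigma+2$. Then $\|A[w]\|_{\mathfrak S^{2q}}\lesssim_\kappa\|w\|_q$.

### 3.1 Near and far interactions

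Let $\mathcal D_R$ be the dyadic intervals of length $R\in2^{\mathbb Z}$. Write $I\approx J$ if their closures meet. A *Whitney pair* is a pair $I\not\approx I'$ in $\mathcal D_R$ whose parents have intersecting closures.

Let $\mathcal W$ be any family of pairs in $\mathcal D_R$ at distance at most $2R$. We claim that
$$\Big\|\sum_{\mathcal W}A_I^*A'_{I'}\Big\|_{\mathfrak S^2}^2\lesssim\sum_{\mathcal W}\|A_I^*A'_{I'}\|_{\mathfrak S^2}^2+\Big(\sum_{I\not\approx J}\|A_IA_J^*\|_{\mathfrak S^2}^2\Big)^{1/2}\Big(\sum_{I\not\approx J}\|A'_I(A'_J)^*\|_{\mathfrak S^2}^2\Big)^{1/2}.\tag{9}$$
To see this, expand the square. Each $(I,I')$ has $O(1)$ partners $(J,J')$ with $J\approx I$ or $J'\approx I'$, and these contribute the first term. For every other partner, cyclicity of the trace bounds the inner product by $\|A_JA_I^*\|_{\mathfrak S^2}\|A'_{I'}(A'_{J'})^*\|_{\mathfrak S^2}$. Cauchy–Schwarz gives the second term.

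Suppose $\|w\|_2^2\le m$ and $\|w'\|_2^2\le m'$. Let $\mu$ be the time marginal of $|w|^2/m+|w'|^2/m'$. For dyadic $R$ put
$$\eta(R)^2=\iint_{|t-t'|\ge R}\frac{d\mu(t)\,d\mu(t')}{|t-t'|^{2\sigma}},\qquad\varepsilon(R)=R^\sigma\sum_{\text{dyadic }S\ge R}\eta(S).$$
Fubini's theorem gives $\sum_RR^{2\sigma}\eta(R)^2\lesssim1$. By Young's inequality,
$$\sum_R\varepsilon(R)^2\lesssim1.\tag{10}$$

Let $C_R=(A_I)_{I\in\mathcal D_R}:\mathcal H_2\to\ell^2(\mathcal H_1)$ be the column operator, and define $C_R'$ likewise.

**Lemma 8.** The following decompositions hold, with $\|\Gamma\|\le3$.

(a) $A[w]^*A[w']=C_R^*\Gamma C_R'+B$, where $\|B\|_{\mathfrak S^2}\lesssim\kappa R^{-\sigma}\varepsilon(R)\sqrt{mm'}$.

(b) If $S\le R$, then $C_R^*C_R=C_S^*\Gamma C_S+B$, where $\|B\|_{\mathfrak S^2}\lesssim\kappa S^{-\sigma}\varepsilon(S)m$.

(c) If $S\ge R$, then $C_RC_R^*=H+B$, where $\|H\|\le3\frac SR\sup_{I\in\mathcal D_R}\|A_I\|^2$ and $\|B\|_{\mathfrak S^2}\lesssim\kappa S^{-\sigma}\varepsilon(S)m$.

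*Proof.* For (a), let $\Gamma$ be the matrix $(1_{I\approx I'})$. The remainder is the sum of $A_I^*A'_{I'}$ over Whitney pairs of all lengths $S\ge R$. By (8) and (9), length $S$ contributes $O(\kappa\,\eta(S)\sqrt{mm'})$ in $\mathfrak S^2$. Sum over $S$.

For (b), use the same decomposition starting from length $S$, keeping only pairs that lie in a common interval of $\mathcal D_R$.

For (c), the entries of $C_RC_R^*$ are $A_IA_J^*$. Put in $H$ those entries for which the ancestors of $I$ and $J$ in $\mathcal D_S$ have intersecting closures. Then $H$ is block tridiagonal, and each block has norm at most $\frac SR\sup\|A_I\|^2$. Apply (8) to the remaining entries and sum their squares. ∎

Define the counting function
$$\mathcal N(\lambda;T)=\inf\{\operatorname{rank}F:\|T-F\|\le\lambda\}.$$
Both $\mathcal N(\lambda+\lambda';T+T')$ and $\mathcal N(\lambda\lambda';TT')$ are at most $\mathcal N(\lambda;T)+\mathcal N(\lambda';T')$. Also
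$$\mathcal N(\lambda;T)=\mathcal N(\lambda^2;T^*T)=\mathcal N(\lambda^2;TT^*),\qquad\mathcal N(\lambda;T)\le\lambda^{-2}\|T\|_{\mathfrak S^2}^2.$$

Suppose $\sup_{I\in\mathcal D_S}\|A_I\|\le\lambda$. Part (c) with $R=S$ bounds $\mathcal N(2\lambda;C_S)$. Inserting this bound in (a) or (b) gives
$$\mathcal N(4\lambda;T)\lesssim\kappa^2\lambda^{-4}S^{-2\sigma}\varepsilon(S)^2m^2\qquad\text{for }T=A[w]\text{ and for }T=C_R,\ R\ge S.\tag{11}$$

### 3.2 Proof of Proposition 7

**Two bounded weights.** Suppose $|w|,|w'|\le1$, so that $\|A_I\|,\|A'_I\|\lesssim|I|$. Write $m=a^q$ and $m'=b^q$, and assume $L=a/b\ge1$. Put $c=\frac1{16}\min(1,\sigma)$.

For each dyadic $\theta$, choose dyadic numbers $S'\le R\le S$ with
$$S'\sim b\theta,\qquad R\sim a\theta L^{-1/4}=\sqrt{ab}\,\theta L^{1/4},\qquad S\sim a\theta L^{1/8}.$$
By (11), applied to $w'$ at length $S'$,
$$\mathcal N(Cb\theta;C_R')\lesssim\theta^{-2q}\varepsilon(S')^2.$$
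In Lemma 8(c) we have $\|H\|\lesssim RS\sim a^2\theta^2L^{-1/8}$ and $\|B\|_{\mathfrak S^2}\lesssim a^2\theta^{-\sigma}L^{-\sigma/8}\varepsilon(S)$. Hence
$$\mathcal N(Ca\theta L^{-c};C_R)\lesssim\theta^{-2q}\varepsilon(S)^2.$$
The remainder in Lemma 8(a) has Hilbert–Schmidt norm $O(ab\,\theta^{-\sigma}L^{-\sigma/4}\varepsilon(R))$. Combining these three bounds,
$$\mathcal N\big(Cab\,L^{-c}\theta^2;\,A[w]^*A[w']\big)\lesssim\theta^{-2q}\big(\varepsilon(S')^2+\varepsilon(R)^2+\varepsilon(S)^2\big).$$
Multiply by $\theta^{2q}$, sum over $\theta$, and use (10). Since (8) is symmetric in $U_1$ and $U_2$, we obtain
$$\|A[w]^*A[w']\|_{\mathfrak S^q}+\|A[w]A[w']^*\|_{\mathfrak S^q}\lesssim ab\,(b/a)^c.\tag{12}$$

**General weights.** By decreasing rearrangement, write $w=\sum_{j\in\mathbb Z}c_j2^{-j/q}w^j$. Here $|w^j|\le1$, the supports are disjoint and have measure at most $2^j$, and $\sum c_j^q\lesssim\|w\|_q^q$. We may assume that the sum is finite.

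Put $T_j=c_j2^{-j/q}A[w^j]$. By (12),
$$\|T_j^*T_l\|_{\mathfrak S^q}+\|T_jT_l^*\|_{\mathfrak S^q}\lesssim c_jc_l\,2^{-c|j-l|/q}.$$
In particular $\|T_j\|_{\mathfrak S^{2q}}\lesssim c_j$.

Fix an integer $N\ge q$ and put $u=q/N\le1$. Apply Hölder's inequality, grouping the adjacent pair of factors with the largest gap:
$$\|T_{j_1}^*T_{j_2}\cdots T_{j_{2N-1}}^*T_{j_{2N}}\|_{\mathfrak S^u}\lesssim2^{-(c/q)\max_i|j_i-j_{i+1}|}\prod_ic_{j_i}.$$
For $u\le1$, the functional $\|\cdot\|_{\mathfrak S^u}^u$ is subadditive [Mc]. Since $\prod_ic_{j_i}^u\le\sum_ic_{j_i}^{2q}$, summing over all words gives
$$\|A[w]\|_{\mathfrak S^{2q}}^{2q}=\big\|(A[w]^*A[w])^N\big\|_{\mathfrak S^u}^u\lesssim\sum_jc_j^{2q}\lesssim\|w\|_q^{2q}.\qquad∎$$

## 4. The estimates in Theorems 1 and 2

From now on $\sigma=\frac{d-1}2$. Then $q=\frac{d+3}2=r_0'$ and $2q=p_0'$. All sharpness statements are proved in Section 7.

**Theorem 1.** By partitions of unity, we may assume that the amplitudes are as in Proposition 5. Take $U_j(t)f=E_jf(\cdot,t)$. Proposition 5 with $R=\operatorname{dist}(I,J)$ gives (8). Proposition 7 then gives
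$$\Big|\int w\sum_j\nu_j\overline{E_1f_j}\,E_2g_j\Big|=\Big|\sum_j\nu_j\langle A[w]g_j,f_j\rangle\Big|\lesssim\|\nu\|_{\ell^{p_0}}\|w\|_{r_0'}.$$
To remove the complex conjugate, replace $\phi_1(\xi)$ by $-\phi_1(-\xi)$. This preserves (H). ∎

**Theorem 2.** By (1) and interpolation we may take $r=r_0$. By scaling we may take $k=1$. Put
$$\mathcal A[V]=\int e^{-it\Delta}V(\cdot,t)e^{it\Delta}\,dt,\qquad\text{so that}\qquad\int\rho_\gamma V=\operatorname{tr}(\gamma\mathcal A[V]).$$
We must show that $\|\mathcal A[w]\|_{\mathfrak S^{2q}}\lesssim\|w\|_q$ for $w=P_1V$.

Take a smooth real partition of unity $\sum_{v\in c\mathbb Z^d}a(\xi-v)=1$ with $\operatorname{supp}a\subset[-c,c]^d$. Write $a_v=a(D-v)$. Then
$$\mathcal A[w]=\sum_e\sum_va_{v+e}\mathcal A[w]a_v,\tag{13}$$
where $e$ runs over the finitely many points of $c\mathbb Z^d$ with $\frac14\le|e|\le4$. By compactness, we can choose $c$ so small that Proposition 5 applies to each pair $a(\cdot-e),a$, with $\phi_j=-|\xi|^2$.

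Fix $e$. The frequency cubes have bounded overlap. Hence the inner sum in (13) is obtained from
$$\mathbf A[w]=\bigoplus_va_{v+e}\mathcal A[w]a_v$$
by composing on both sides with bounded operators. The operator $\mathbf A[w]$ has the form considered in Section 3, with $\mathcal K=\ell^2$.

By Galilean invariance, its $v$-th block is unitarily equivalent to $a_e\mathcal A[w^v]a_0$, where $w^v(x,t)=w(x+2tv,t)$. Moreover,
$$\sum_v\omega(x-2tv,t)\lesssim\langle t\rangle^{1-d}\big(\langle t\rangle/|t|\big)^d=\langle t\rangle|t|^{-d}.\tag{14}$$
Apply Proposition 5 to each block and sum. Since $\min(R,1)^2\langle R\rangle R^{-d}\lesssim R^{1-d}$, the operator $\mathbf A$ satisfies (8). Proposition 7 completes the proof. ∎

By scaling, the corresponding operator $\mathbf A_k$, built from cubes of side $\sim k$, satisfies (8) with $\kappa\lesssim1/k$.

## 5. The estimates in Theorem 3

In Sections 5 and 6, frequencies are at least $1$, and $P_1$ includes all lower frequencies. Let $\Pi_N$ be the corresponding sharp dyadic projections.

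By translation invariance, any estimate on $Q$ holds for the norm $\sup_Q\|\cdot\|_{L^r(Q)}$. Convolution with an $L^1$ kernel is bounded in this norm. Thus, on functions of frequency $\sim k$, applying $\langle D\rangle^s$ changes the norm by a factor $\sim k^s$.

**Part (a).** Let $\mathcal G$ be the set of $(\alpha,\beta,s)$ such that
$$\|\mathcal A[P_kV]\|_{\mathfrak S^{1/\beta}}\lesssim k^{-s}\|V\|_{1/\alpha}\qquad\text{for all }k\ge1\text{ and all }V\text{ supported in }Q.$$
This set is convex, by interpolation. It is also preserved when any coordinate decreases, subject to $\alpha,\beta\ge0$. We show that its closure contains the following points.

| Point | $\alpha$ | $\beta$ | $s$ |
|---|---|---|---|
| $X_1$ | $\frac1{d+1}$ | $\frac1{2d+2}$ | $\frac12$ |
| $X_2$ | $\frac2{d+3}$ | $\frac1{d+3}$ | $\frac2{d+3}$ |
| $X_3$ | $\frac2{d+2}$ | $\frac1{d+2}$ | $0$ |
| $Y_1$ | $\frac1{2d}$ | $\frac1{2d}$ | $\frac12$ |
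| $Y_2$ | $\frac1{d+1}$ | $\frac1{d+1}$ | $\frac1{d+1}$ |

The point $X_3$ is (1), which also handles $k=1$ at $X_1$ and $X_2$. The point $X_2$ is Theorem 2.

*The point $X_1$.* Let $|V|\le1_E$ with $E\subset Q$, and put $w=P_kV$. Then $|w|\lesssim\langle x\rangle^{-2}$ and $\|w\|_2^2\lesssim|E|$. In each block of $\mathbf A_k$, at least one of the two frequency cubes lies in $|\xi|\gtrsim k$. Use (2) for that factor and conservation of mass for the other. This gives
$$\|\mathbf A_k[w_I]\|\lesssim(|I|/k)^{1/2}.$$
Now apply (11) with $S\sim k\lambda^2$ and $\kappa\lesssim1/k$:
$$\mathcal N(\lambda;\mathbf A_k[w])\lesssim(k\lambda^2)^{-(d+1)}|E|^2.$$
Thus $V\mapsto\mathcal A[P_kV]$ maps $L^{d+1,1}(Q)$ to weak $\mathfrak S^{2d+2}$ with norm $O(k^{-1/2})$. Consequently $(\alpha,\beta,\frac12)\in\mathcal G$ whenever $\alpha<\frac1{d+1}$ and $\beta<\frac1{2d+2}$.

*The points $Y_1,Y_2$.* We have
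$$\begin{aligned}
\|\Pi_N\mathcal A[P_kV]\Pi_{N'}\|&\lesssim(NN')^{-1/2}\|V\|_\infty,\\
\|\Pi_N\mathcal A[P_kV]\Pi_{N'}\|_{\mathfrak S^2}^2&\lesssim\min(N,N')^{d-1}k^{-1}\|V\|_2^2.
\end{aligned}\tag{15}$$
The first bound follows from (2), and from conservation of mass at frequency $1$.

For the second, the Fourier kernel of $\mathcal A[w]$ is a constant times $\hat w(\xi-\xi',|\xi'|^2-|\xi|^2)$. For fixed $\zeta=\xi-\xi'$, the last argument is affine in $\xi$, with gradient of length $2|\zeta|$. The squared norm is therefore at most
$$C\min(N,N')^{d-1}\iint|\hat w(\zeta,\tau)|^2\,|\zeta|^{-1}\,d\zeta\,d\tau.$$
The region $|\zeta|\le1$ contributes $O(\|V\|_2^2)$ to this integral, because $V$ is supported in $Q$ and $d\ge2$.

A block vanishes unless $N\sim N'\gtrsim k$ or $\max(N,N')\sim k$. For $\alpha=\beta<\frac1{d+1}$, interpolating (15) and summing gives the bound
$$k^{-\beta}\sum_{N\gtrsim k}N^{(d+1)\beta-1}+k^{-1/2}\sum_{N\lesssim k}N^{d\beta-1/2}\lesssim k^{-\min(1/2,\,1-d\beta)}\log(2k).$$
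This yields $Y_1$ and $Y_2$.

*Interpolation.* Let $X_i'$ be $X_i$ with $\beta$ replaced by $0$. Let $Y_i'$ be $Y_i$ with $\alpha$ replaced by $0$, and let $O=(0,0,\frac12)$. The region $\{\alpha,\beta\ge0:\ s_\circ\ge0\}$ is tiled by the projections of the polygons
$$OX_1'X_1Y_1Y_1',\quad X_1'X_2'X_2X_1,\quad X_2'X_3'X_3X_2,\quad X_1X_2Y_2Y_1,\quad X_2X_3Y_2,\quad Y_1'Y_1Y_2Y_2'.$$
These polygons lie, in order, on the graphs of the six functions defining $s_*$. By convexity and monotonicity, $(\alpha,\beta,s)\in\mathcal G$ whenever $s_\circ>0$ and $s<s_*$. Duality and summation over $k$ prove (a).

**Part (b).** The proof of (15) also applies with $P_k$ omitted and $k=1$. Hence
$$\|\Pi_N\mathcal A[V]\Pi_N\|_{\mathfrak S^{1/\beta}}\lesssim N^{-s}\|V\|_{1/\alpha}$$
holds at $(0,0,1)$ and at $(\frac1{d+1},\frac1{d+1},0)$. It holds at $X_3$ by (1). Monotonicity and interpolation give it with $s=s_\circ$ throughout the region.

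We may assume $V\ge0$. Then $\mathcal A[V]\ge0$, so the $(N,N')$ block has norm $O((NN')^{-s_\circ/2}\|V\|_{1/\alpha})$. After multiplication by $(NN')^{s/2}$, these bounds are summable for $s<s_\circ$. ∎

## 6. The estimate in Theorem 4

In the setting of Proposition 5 we have, for every $\epsilon>0$,
$$\|A[w]\|_{\mathfrak S^4}^4\lesssim\iint|w(z)|^2|w(z')|^2\langle t-t'\rangle^\epsilon\,\omega(z-z')\,dz\,dz'.\tag{16}$$
Indeed, split $A[w]^*A[w]$ into the pairs $I\approx I'$ in $\mathcal D_1$ and the Whitney pairs of lengths $R\ge1$. By (9) and Proposition 5, the squared Hilbert–Schmidt norm of the part at length $R$ is at most $CR^{-\epsilon}$ times the right side of (16). Take square roots and sum.

**Reduction to short times.** We may assume $\gamma\ge0$. Linearize the supremum by a measurable function $t(x)$. Let $\mu$ be the image of Lebesgue measure on the unit ball under $x\mapsto(x,t(x))$. Define $S_N:L^2\to L^2(\mu)$ by $S_Nf=e^{it\Delta}P_Nf$. Hölder's inequality gives
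$$\int\rho_\gamma\,d\mu\lesssim\|\langle D\rangle^s\gamma\langle D\rangle^s\|_{\mathfrak S^p}\Big(\sum_NN^{-s}\|S_N\|_{\mathfrak S^{2p'}}\Big)^2.$$
It therefore suffices to prove
$$\|S_NS_N^*\|_{\mathfrak S^u}\lesssim N^{\frac12+\frac{d-1}u+\epsilon}\qquad\text{for }u=2\text{ and }u=4.\tag{17}$$

By the dispersive estimate and nonstationary phase, the kernel of $S_NS_N^*$ is $O(N^d\langle N(x-x')\rangle^{-d/2})$. This proves (17) for $u=2$, and also for $u=4$ when $N$ is bounded.

For large $N$, the kernel is $O(N^{-M})$ when $|x-x'|\le2$ and $|t-t'|\ge C/N$. Split $\mu=\sum\mu_I$ over time intervals of length $C/N$. Then $S_NS_N^*$ is block tridiagonal, up to an error $O(1)$ in $\mathfrak S^2$. It remains to show that
$$\|P_N\mathcal A[\mu_I]P_N\|_{\mathfrak S^4}^4\lesssim N^{d+1+\epsilon}\|\mu_I\|,\tag{18}$$
where $\|\mu_I\|$ denotes total mass.

**Proof of (18).** Decompose $\mu_I$ into $P_{\le k_0}\mu_I$, where $k_0\sim N^{1/2}$, and the pieces $P_k\mu_I$ with $k_0<k\lesssim N$. Higher frequencies contribute nothing. There are $O(\log N)$ pieces.

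Rescale the piece of frequency $k$ to frequency $1$. The measure $\mu_I$ becomes a measure $\nu$ with these properties:

- its mass is $k^d\|\mu_I\|$;
- its $x$-marginal is at most Lebesgue measure on $|x|\le k$;
- its time support has length $O(\tau)$, where $\tau=k^2/N$.

Decompose as in (13). Only the blocks with $|v|\lesssim L:=N/k$ occur.

Each block $a_e\mathcal A[\,\cdot\,]a_0$ depends only on a fixed compact set of space-time frequencies of its argument. We may thus write the $v$-th block as $a_e\mathcal A[w_v]a_0$, where $w_v=\nu^v*\varphi$ for a fixed Schwartz function $\varphi$.

The $x$-projection of a unit cube sheared by $v$ has measure $O(L)$. Hence $\|w_v\|_\infty\lesssim L$, and $|w_v|^2\lesssim L\,\nu^v*|\varphi|$. Convolution with $|\varphi|$ increases $\langle t\rangle^\epsilon\omega$ by at most a constant factor. So (16) gives
$$\|a_e\mathcal A[w_v]a_0\|_{\mathfrak S^4}^4\lesssim L^2\tau^\epsilon\iint\omega(z-z')\,d\nu^v\,d\nu^v.\tag{19}$$

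For the piece $P_{\le k_0}\mu_I$, all $|e|\le4$ occur, and (H) may fail. In this case $\tau\sim1$, so the block has operator norm $O(L)$. Its squared Hilbert–Schmidt norm is $O(\iint\omega\,d\nu^vd\nu^v)$, since $|K_1K_2|\lesssim\omega$ by dispersion and (5). Thus (19) holds for this piece too.

Finally,
$$\sum_{|v|\lesssim L}\omega(x-2tv,t)\lesssim\langle t\rangle L^d\langle x\rangle^{-d}.$$
Indeed, by (14) the sum is $O(\langle t\rangle\min(L^d,|t|^{-d}))$, which suffices if $|x|\lesssim1+L|t|$. Otherwise each term is $O(\langle t\rangle\langle x\rangle^{-d})$.

Summing (19) over $v$ therefore gives at most a constant times
$$L^{d+2}\,\tau^{1+\epsilon}\,k^d\|\mu_I\|\log N\lesssim N^{d+1+2\epsilon}\|\mu_I\|.$$
Since $\epsilon$ is arbitrary, this proves (18) and the maximal inequality.

By density, $\gamma\mapsto\rho_\gamma$ extends to a map into $L^1_{\rm loc}(\mathbb R^d;C[-1,1])$. This gives the convergence statement. ∎

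## 7. Sharpness

**Theorem 1.** Fix $\xi_j^0$ with $a_j(\xi_j^0)\ne0$, and put $\theta=\xi_1^0-\xi_2^0$. By (H), the function $\Phi_1(\xi)-\Phi_2(\xi-\theta)$ is constant on a hypersurface through $\xi_1^0$. On it choose $\sim R^{d-1}$ points $\xi_j$ that are $1/R$-separated and close to $\xi_1^0$.

Let $f_j$ and $g_j$ be the normalized indicators of $B(\xi_j,c/R)$ and $B(\xi_j-\theta,c/R)$, with $c$ small. Then $|\sum_j\overline{E_1f_j}E_2g_j|\gtrsim R^{-1}$ for $|z|\le R$. An $\ell^p$ bound forces
$$-1+\frac{d+1}{r_0}\le\frac{d-1}p,$$
which is $p\le p_0$. The conjugate is removed as in Section 4.

**A family of examples.** Fix a normalized $\psi\in\mathcal S(\mathbb R)$ with $\hat\psi\ge0$ supported in $[-\frac1{10},\frac1{10}]$. Then $|e^{it\partial^2}\psi(x)|\gtrsim1$ for $|x|\le10$ and $|t|\le1$. We also write $\psi$ for its tensor powers, and $x=(x_1,x')$.

Let $T^{1/2}\le L\le kT$ and $h\ge T^{1/2}$. Define
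$$f=(kT)^{-1/2}e^{ikx_1}\psi\Big(\frac{x_1}{kT}\Big),\qquad g=L^{-1/2}\psi\Big(\frac{x_1}L\Big),\qquad u_j=h^{-\frac{d-1}2}e^{ij\cdot x'/h}\psi\Big(\frac{x'}h\Big),$$
for $j\in\mathbb Z^{d-1}$ with $|j|\le h^2/T$. The $u_j$ are orthonormal, and their number is $m\sim(h^2/T)^{d-1}$.

Put $\gamma=\sum_j|f\otimes u_j\rangle\langle g\otimes u_j|$. Its density has spatial frequency $\sim k$. On the box $|t|\le T$, $|x_1|\le L$, $|x'|\le h$ it satisfies $|\rho_\gamma|\gtrsim m(kTL)^{-1/2}h^{1-d}$. Therefore
$$\frac{\|\rho_\gamma\|_{L^r(\text{box})}}{\|\gamma\|_{\mathfrak S^p}}\gtrsim\Big(\frac{TL}k\Big)^{1/2}(TLh^{d-1})^{-\alpha}\Big(\frac{h^2}T\Big)^{(d-1)\beta}.\tag{20}$$
Splitting $\gamma$ into four nonnegative operators shows that the resulting conditions are also necessary for nonnegative data.

**Theorem 2.** Take $k=1$ and $L=T$ in (20). Letting $h\to\infty$ forces $2\beta\le\alpha$, that is, $p\le\frac{2r}{r+1}$. Taking $h=T^{1/2}\to\infty$, where a single $u_j$ suffices, forces $r\ge r_0$.

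**Theorem 3(a).** Let $k\to\infty$ in (20), with $(T,L,h)$ equal to
$$(1,1,1),\quad(k^{-1},1,k^{-1/2}),\quad(k^{-2},k^{-1},k^{-1}),\quad(k^{-1},1,1),\quad(k^{-2},k^{-1},1).$$
These give the first five bounds in $s_*$.

For the sixth, take the fourth example and multiply both $f$ and $g$ by $e^{ikx_1}$. The bound $|\rho_\gamma|\gtrsim k^{d-1}$ on the box persists. Put
$$\tilde\gamma=\sum_{0\le l<k}\pm\gamma(-l/k).$$
The sequences $(e^{-il\partial^2/k}f)_l$ and $(e^{-il\partial^2/k}g)_l$ satisfy Bessel's inequality with a uniform constant. To see this, use $\xi^2/k$ as the frequency variable and apply Parseval's identity for Fourier series.

It follows that $\|\tilde\gamma\|\lesssim1$. Also $\|\tilde\gamma\|_{\mathfrak S^1}\lesssim k^d$, so $\|\tilde\gamma\|_{\mathfrak S^p}\lesssim k^{d/p}$. Averaging over signs gives a choice with $\|\rho_{\tilde\gamma}\|_{L^1(Q)}\gtrsim k^{d-1}$. Hence $s\le1-d\beta$.

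**Theorem 3(b) and the case $s_\circ<0$.** Consider three nonnegative operators localized at frequency $\sim k$.

1. The projection onto $k^{d/4}e^{ikx_1}\psi(k^{1/2}x)$. Its density is $\gtrsim k^{d/2}$ on a subset of $Q$ of measure $\sim k^{-(d+2)/2}$.
2. The projection onto the span of the functions $e^{ij\cdot x}\psi(x)$, where $j\in\mathbb Z^d$, $|j|\le k$ and $j_1\ge k/2$. Its density is $\gtrsim k^d$ for $|x|\le1$ and $|t|\le1/k$.
3. The sum of the $k$ time translates of the second operator by multiples of $1/k$. Its density is $\gtrsim k^d$ on a set of unit size. The Bessel argument above bounds its $\mathfrak S^p$ norm by $Ck^{(d+1)/p}$.

The ratios $\|\rho\|_{L^r(Q)}/\|\gamma\|_{\mathfrak S^p}$ are at least constant multiples of
$$k^{-1+\frac{d+2}2\alpha},\qquad k^{-1+\alpha+d\beta},\qquad k^{-1+(d+1)\beta}.$$
Applying (b) to $\langle D\rangle^{-s/2}\gamma\langle D\rangle^{-s/2}$ forces $s\le s_\circ$. Taking $s=0$ gives the last assertion of the theorem.

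**Theorem 4.** Take the $u_j$ with $h=1$ and $T=1/k$. Let $\gamma$ be the projection onto the span of the functions $k^{1/4}e^{ikx_1}\psi(k^{1/2}x_1)u_j(x')$. Then $\rho_\gamma(x,x_1/2k)\gtrsim k^{d-1/2}$ for $|x|\le1$. The right side of the maximal inequality is $O(k^{2s+(d-1)/p})$. Hence $s\ge\frac14+\frac{d-1}{2p'}$. ∎
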